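\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\uv}{G^{\rm uv}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{\textbf{MAGNETOSTRICTION TRANSITION AT ARBITRARILY WEAK COUPLING}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Ising model on a two-dimensional harmonic crystal at constant pressure. We prove that an \textit{arbitrarily weak} dependence of the exchange interaction on the interatomic distances produces a first order transition, at which the volume jumps. This establishes, in dimension two, the effect predicted by Larkin and Pikin in 1969. No elastic isotropy is assumed.
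\end{abstract}

\section{Model and main theorem}

The exchange interaction in a magnet depends on the distances between its atoms. This magnetoelastic coupling can replace the Curie point by a first order transition with a jump of the volume; for early mean-field theories see \cite{D,BR}. Larkin and Pikin \cite{LP} predicted that this happens \textit{however weak the coupling is}, provided the crystal resists shear and the specific heat of the rigid magnet diverges. Their argument concerns an isotropic continuum, and it assumes that phonons do not remove the divergence. It was developed by non-rigorous renormalization group methods in \cite{Sak,BH,MLIA}; see \cite{CCCL} for a recent account. (The solvable model of \cite{BE} has no shear forces.)

Shlosman and Zagrebnov \cite{SZ} proved, by reflection positivity, that a short-range model can have such a jump. Their coupling is very strong, and their bond lengths are free variables rather than distances between atoms. They had first tried independent springs, without success; in two dimensions, integrating out independent springs just gives back Onsager's model. At weak coupling the rigorous theory covers finite-range perturbations of the planar Ising model, which leave its critical behaviour unchanged \cite{Sp,GGM,O}. It does not cover phonons, which induce between the bond energies a non-summable interaction of order $|x|^{-2}$.

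Below we prove the prediction of \cite{LP} for a two-dimensional crystal with genuine atomic displacements. We know of no earlier proof.

Let $\Lambda=(\Z/n\Z)^2$, with $n$ a power of $2$. The atom $x\in\Lambda$ carries a spin $\sigma_x=\pm1$ and sits at $(1+a)x+u_x$. Here $a\in\R$ is the dilation of the sample, $u_x\in\R^2$ and $\sum u_x=0$. In the harmonic approximation the bond $xy$ is elongated by
\[
r_{xy}=a|y-x|+(u_y-u_x)\cdot\frac{y-x}{|y-x|}.
\]
The Hamiltonian, with sums over unordered pairs, is
\[
H=-\sum_{|x-y|=1}(J-\gamma r_{xy})\sigma_x\sigma_y+\frac\mu2\sum_{|x-y|=1}r_{xy}^2+\frac\lambda2\sum_{|x-y|=\sqrt2}r_{xy}^2+2Pa|\Lambda| .
\]
The parameter $\gamma$ is the magnetoelastic coupling and $P$ is the pressure. The diagonal springs $\lambda$ provide the resistance to shear.

Let $\mathcal G(\beta,P)$ be the limit of $-(\beta|\Lambda|)^{-1}\log\sum_\sigma\int e^{-\beta H}da\,du$ along any subsequence of volumes for which it exists. Such subsequences exist by convexity, and our result holds for each of them. The mean dilation $\bar a(\beta,P)$ is one half of the right derivative of $\mathcal G$ in $P$. We put $K_c=\frac12\log(1+\sqrt2)$.

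\begin{theorem}\label{main}
Let $J,\mu,\lambda>0$ and $P\in\R$ be arbitrary. There is a constant $C$ such that for every small enough $\gamma>0$ one can find an inverse temperature $\beta_\gamma$ with the following properties:
\begin{itemize}
\item the function $\beta\mapsto\bar a(\beta,P)$ is discontinuous at $\beta_\gamma$, with oscillation at least $e^{-C/\gamma^2}$;
\item at $(\beta_\gamma,P)$ the left and right derivatives of $\mathcal G$ in $P$ differ by at least $e^{-C/\gamma^2}$;
\item $\beta_\gamma J\to K_c$ as $\gamma\to0$.
\end{itemize}
\end{theorem}

The proof uses only the properties (a) and (b) of the phonon interaction listed in Section 2, so it applies to every harmonic crystal which has them. The theorem is thermodynamic. The following statements remain \textit{conjectures}:
\begin{itemize}
\item there is only one transition, the contracted phase is magnetized and the expanded one is not;
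\item the same holds in dimension three.
\end{itemize}

\section{Reduction to the specific heat}

Put $\varepsilon_b=\sigma_x\sigma_y$ for a nearest-neighbour bond $b=xy$. We regard $\varepsilon$ as a field with a horizontal and a vertical component, located at the midpoints of the bonds, and take Fourier transforms accordingly. Let $e_\pm=(1,\pm1)/\sqrt2$. Up to a factor which is smooth in $\beta,P$, integration over $u$ and $a$ gives
\begin{equation}\label{Z}
Z(K,g)=\sum_\sigma\exp\Big(K\sum_b\varepsilon_b+\frac g2\langle\varepsilon,V\varepsilon\rangle\Big),\quad g=\beta\gamma^2,\quad K=\beta(J+\gamma v_0P).
\end{equation}
Here $v_0=(\mu+2\lambda)^{-1}$, $V(0)=v_0e_+e_+^T$, and for $k\ne0$
\[
V(k)=B\Big(\mu B^2+4\lambda\sum_\pm\sin^2\tfrac{k_1\pm k_2}2\,e_\pm e_\pm^T\Big)^{-1}B,\quad B={\rm diag}\big(2\sin\tfrac{k_1}2,2\sin\tfrac{k_2}2\big).
\]
This symbol has two properties.
\begin{itemize}
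\item[(a)] It is real, symmetric, invariant under the symmetries of the square and smooth for $k\neq0$, and its derivatives of order $p\ge0$ are $O(|k|^{-p})$.
\item[(b)] $\limsup_{k\to0}e_+\cdot V(k)e_+<v_0$.
\end{itemize}
The first holds because the inverted matrix is at least $c|k|^2$. For the second, consider a long plane wave with strain tensor $(u_{ij})$, and put $x_\pm=(u_{11}\pm u_{22})/\sqrt2$. Its energy density is asymptotically $\frac12[(\mu+2\lambda)x_+^2+\mu x_-^2+4\lambda u_{12}^2]$. The strain of a plane wave has non-positive determinant, that is, $x_+^2\le x_-^2+2u_{12}^2$. So the energy is at least $\frac12[\mu+2\lambda+\min(\mu,2\lambda)]x_+^2$. Since $\frac12e_+\cdot Ve_+$ is the maximum of $x_+$ minus the energy, (b) follows.

Fix $v_1$ strictly between the two sides of (b), and put $\delta=v_0-v_1$. From now on $V$ and $Z$ are as above, but with $V(0)=v_1e_+e_+^T$. Let $\Psi(K,g)=\lim|\Lambda|^{-1}\log Z$, along a further subsequence if necessary. The part of the interaction which we have removed is of Curie--Weiss type. Hence the corresponding limit for the original model is
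\begin{equation}\label{max}
\max_s\Big[\Psi(s,g)-\frac{(s-K)^2}{\delta g}\Big].
\end{equation}
This separation of the uniform mode is the idea of \cite{LP}. What has to be proved is that the second derivative of $\Psi$ becomes large, in the following sense.

\begin{proposition}\label{heat}
For every $M$ there is $C$, and for every $M$ and $\epsilon>0$ there are $\tau>0$ and $C_*$, such that the following holds for $g_0$ small. Let $\mathcal C\subset\R\times[g_0,2g_0]$ be a connected set which meets both $\{K\le K_c-\epsilon\}$ and $\{K\ge K_c+\epsilon\}$. Then there is a point $(K,g)\in\mathcal C$ with $|K-K_c|\le\epsilon$, and numbers $1\le\ell\le e^{C/g}$, $\bar\chi\ge M/g$, $c_0,c_1$, such that
\[
\Big|\ell^2\,\Psi(K+t/\ell,g)-c_0-c_1t-\tfrac12\bar\chi t^2\Big|\le C_*\qquad\text{for }|t|\le\tau .
\]
\end{proposition}

\noindent\textbf{Proof of Theorem \ref{main}.} Let $\beta J$ run over $[0.4,0.5]$, an interval containing $K_c$. Let $s_+(\beta)$ be the largest maximizer in (\ref{max}), and let $s_-(\beta)$ be the lower semicontinuous envelope of $s_+$. Then $s_-$ is also a maximizer, and $|s_\pm-K|\le\delta g$. Differentiating (\ref{max}) we get
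\begin{equation}\label{abar}
\bar a=-v_0P-\gamma v_0\,(s_+-K)/(\delta g).
\end{equation}
The set $\mathcal C=\{(s,\beta\gamma^2):s_-(\beta)\le s\le s_+(\beta)\}$ is connected, because $s_+$ is upper and $s_-$ is lower semicontinuous. Apply Proposition \ref{heat} with $M=4/\delta$, and let $(s_0,\beta_\gamma\gamma^2)$ be the point it provides.

At $s=s_0+t/\ell$ the bracket in (\ref{max}), multiplied by $\ell^2$, is within $C_*$ of a quadratic polynomial in $t$ with leading coefficient at least $1/(\delta g)$. For small $g$ and $|t|\le\tau/2$, its value at $t$ is therefore smaller than the mean of its values at $t\pm\tau/2$. So no maximizer lies within $\tau/(2\ell)$ of $s_0$. Since $s_-\le s_0\le s_+$, we obtain $s_+-s_-\ge\tau/\ell$. This gives the first two statements, by (\ref{max}) and (\ref{abar}). The third follows on letting $\epsilon$ tend to zero slowly with $\gamma$.\qed

Our strategy for Proposition \ref{heat} is the following.
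\begin{itemize}
\item We write $V$ as a short-range interaction minus a positive operator. The sign of the latter allows us to replace the Gaussian phonon variables by bounded ones, at a negligible cost.
\item We integrate the Ising fermions scale by scale. The phonons are always integrated $d$ scales ahead, so that the bounded fields which remain are small.
\item We show that each step adds to the specific heat an amount of order $y^2$, where $y$ is the running fermion--phonon coupling, while $\log y$ changes by $O(gy^2)$ on average. So the specific heat reaches $M/g$ before $y$ can become small.
\end{itemize}
The fermionic part follows \cite{GK,BG,Sp,GGM,GMR}. Band-limited majorants, which we use in the first step, are a classical tool of Fourier analysis \cite{Va}.

\section{Bounded fields and Grassmann variables}

We will choose parameters in the order $L,\rho,d,\nu^*,\ell_0,g_0$. The integers $L,d,\ell_0$ are large, $L$ and $\ell_0$ are powers of $2$, and $\rho,\nu^*,g_0$ are small. Constants $C,c$ depend only on $V$ and $M$. The constants $C_L$ may also depend on $L$, and $C_\rho$ on $L$ and $\rho$. The constants $C_*$ may depend on all the parameters except $g_0$.

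(1) \textit{Bounded fields.} Let $T(k)$ be the finite-range symbol with diagonal entries $\frac{v_1+v'}2+v''(2-\cos k_1-\cos k_2)$ and off-diagonal entries $\frac{v_1-v'}2\cos\frac{k_1}2\cos\frac{k_2}2$. Take $v'$ large, and then $v''$ large. By the choice of $v_1$, the symbol $Q=T-V$ satisfies $Q(k)\ge c$ for $k\ne0$, while $Q(0)=v'e_-e_-^T$.

Fix a smooth radial function $0\le f\le1$, equal to $1$ for $|k|\le\frac12$ and to $0$ for $|k|\ge1$, with $\sqrt{1-f^2}$ smooth. Put $\ell_j=\ell_0L^j$ and $f_j(k)=f(L^d\ell_jk)$. For any $N$,
\[
gV=gV^{\rm sr}-\sum_{j<N}\Delta_j-gQf_N^2,\qquad\Delta_j=gQ(f_j^2-f_{j+1}^2),
\]
where $V^{\rm sr}=T-Q(1-f_0^2)$ is smooth.

We place the origin at a site of the dual lattice. For $x\in L^d\ell_j\Z^2$, translate by $x$ the two columns of the kernel of $L^d\ell_j\Delta_j^{1/2}$. Call the resulting functions $w_\alpha$; the indices $\alpha$ so obtained form the \textit{shell} $j$. Poisson summation gives $\Delta_j=\sum_\alpha w_\alpha\otimes w_\alpha$. So the shells contribute to the Gibbs weight the factors $e^{-\eta_\alpha^2/2}$, where $\eta_\alpha=\langle w_\alpha,\varepsilon\rangle$ and $|\eta_\alpha|\le C_*\ell_N$. Put
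\[
A=g_0^{-1/2}\rho L^{d-1/8},\qquad z_0=e^{-A^2/2},\qquad
\mathsf p_z(d\xi)=\mathbf 1_{|\xi|\le A}\,\frac{e^{-\xi^2/2}d\xi}{\sqrt{2\pi}}+z\,\delta_0(d\xi),
\]
and let $\varphi_z(\eta)=\int e^{i\xi\eta}\mathsf p_z(d\xi)$. For an external field $h$ define
\[
\hat Z(h,z)=\sum_\varepsilon\exp\Big(\sum_b(K+h_b)\varepsilon_b+\frac g2\langle\varepsilon,V^{\rm sr}\varepsilon\rangle\Big)\prod_\alpha\varphi_z(\eta_\alpha).
\]
The product is over the shells $j<N$. The sum is over all $\varepsilon$ whose product around each plaquette is $1$. For real $h$ and $z\ge z_0$ the weights are positive.

\begin{lemma}\label{comp}
Let $h$ be a real constant and $\hat\E$ the expectation defined by $\hat Z(h,z_0)$. Up to errors $o(|\Lambda|)$,
\[
0\le\log\frac{\hat Z(h,z_0)}{Z(K+h,g)}\le\frac g2\,\hat\E\langle\varepsilon,Qf_N^2\varepsilon\rangle+C_*\ell_N^2\log\frac{\hat Z(h,2z_0)}{\hat Z(h,z_0)} .
\]
\end{lemma}

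\pf Every allowed $\varepsilon$ comes from a spin configuration after at most $2n$ changes of sign along two fixed loops. As $V$ is bounded, these change the exponent in (\ref{Z}) by $O(n^{3/2})$. So we may use the same sum in $Z$ and $\hat Z$.

We have $e^{-\eta^2/2}\le\varphi_{z_0}(\eta)\le e^{-\eta^2/2}+2z_0$, and $Q\geq0$. This gives the lower bound. With $x=z_0e^{\eta^2/2}$, it also gives
\[
\log\big(\varphi_{z_0}e^{\eta^2/2}\big)\le\log(1+2x)\le C(1+\eta^2)\log\Big(1+\frac x{1+2x}\Big)\le C(1+\eta^2)\log\frac{\varphi_{2z_0}}{\varphi_{z_0}} .
\]
The upper bound follows by applying Jensen's inequality for $\hat\E$, first to $Z/\hat Z(h,z_0)$ and then to $\hat Z(h,2z_0)/\hat Z(h,z_0)$.\qed

Writing each $\varphi_z$ as an integral amounts to adding $i\sum\xi_\alpha w_\alpha$ to $h$. Below, $h$ denotes this total field. It is a band-limited function $\R^2\to\mathbb C^2$, evaluated at the midpoints, and $\bar h=(h_1+h_2)/2$.

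(2) \textit{Grassmann variables.} The bonds with $\varepsilon_b=-1$ form an even subgraph of the dual lattice, with weights $t_b=e^{-2(K+h_b)}$. Put four Grassmann variables $\theta_{x,0},\dots,\theta_{x,3}$ at each dual site. Let $\Theta_b$ be $\theta_{x,0}\theta_{x+(1,0),2}$ for a horizontal and $\theta_{x,1}\theta_{x+(0,1),3}$ for a vertical dual bond. We use the following classical fact, see \cite{Sam} and \cite[Sec.~1.2]{GGM}. For each of the four periodic or antiperiodic boundary conditions $\iota$, the Berezin integral of
\begin{equation}\label{act}
\exp\Big(\sum_x\sum_{p<q}\theta_{x,p}\theta_{x,q}+\sum_bt_b\Theta_b\Big)
\end{equation}
is the sum of $\pm\prod t_b$ over even subgraphs, with signs independent of the weights. A half-sum of the four integrals, with suitable signs, makes all these signs positive. Consequently, for real external field and $z\ge z_0$,
\begin{equation}\label{four}
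\hat Z=\tfrac12\sum_\iota\pm\hat Z_\iota,\qquad|\hat Z_\iota|\le\hat Z .
\end{equation}

Put $\theta_{p+4}=-\theta_p$. Then (\ref{act}) is invariant under the rotation by $\pi/2$ combined with $\theta_p\mapsto\theta_{p+1}$, and under the reflection in the first axis combined with $\theta_p\mapsto i\theta_{-p}$. At $t_b=t_c=\sqrt2-1$ its symbol is singular only at $k=0$, where the null space is
\begin{equation}\label{null}
\theta_p=t_c^{-1/2}\big(\psi_1\cos\tfrac{3\pi p}4+\psi_2\sin\tfrac{3\pi p}4\big).
\end{equation}
Substitute (\ref{null}) in (\ref{act}) at $K=K_c$. To first order in the gradients and in $h$, the exponent becomes $-\frac12\langle\psi,D\psi\rangle+\frac12\langle\psi,4\bar h\,\s\,\psi\rangle$, where
\[
D(k)=i\begin{pmatrix}k_2&k_1\\k_1&-k_2\end{pmatrix},\qquad\s=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad(D^{-1}\s)^2=-|k|^{-2}.
\]
We write $\E_G$ for the Gaussian Grassmann integral with weight $e^{-\frac12\langle\psi,G^{-1}\psi\rangle}$. For a quadratic exponent,
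\begin{equation}\label{gauss}
\log\E_Ge^{\frac12\langle\psi+\cdot,\Sigma(\psi+\cdot)\rangle}=\tfrac12{\rm Tr}\log(1-G\Sigma)+\tfrac12\langle\psi,\Sigma(1-G\Sigma)^{-1}\psi\rangle .
\end{equation}

\section{Basic estimates}

At step $j$ we measure lengths in units $\ell_j$, the field $\psi$ in units $\ell_j^{-1/2}$, and $h$ in units $\ell_j^{-1}$. The field $\psi$ then has momenta $|k|\le1$, and $h$ has momenta $|k|\le L^{-d}$.

A \textit{potential} is a power series in $\psi$, $h$ and $z$, even in $\psi$ and invariant under the above symmetries. A term with $p$ legs $\psi$ and $q$ legs $h$ has as its kernel a measure on $(\R^2)^{p+q}$. Each term belongs to a \textit{class} $l\in\{0,\dots,d\}$ and is periodic under $L^l\Z^2$. A term produced from several others gets the highest of their classes. We put $\zz_j=e^{-A^2/4}L^{-3j}$ and
\[
\|U\|_{\ff,\bb}=\sum_{p,q,r,l}\ff^p\,\bb^q\,\zz_j^r\,L^{3l}\,|U_{pqrl}| ,
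\]
where $r$ is the power of $z$. Here $|U_{pqrl}|$ is the total variation of the kernel per unit area, weighted by $(1+{\rm diam})^2$, and minimized over the kernels which give the same function of band-limited fields. Terms without legs are always set aside. We abbreviate
\[
\|\cdot\|=\|\cdot\|_{L^{1/4},\,\rho},\qquad\|\cdot\|'=\|\cdot\|_{L^{1/8},\,\rho L^{-1/4}} .
\]

We estimate potentials in the plane. On the torus, for each $\iota$, the same expansions hold with periodized covariances, and they are dominated by the same convergent sums. By dominated convergence, each operation differs from its planar version by a potential whose norm tends to zero as $n\to\infty$. For given $g$ we perform finitely many operations. So we use the planar values of all couplings and carry these differences along as errors $o(1)$. (For periodic boundary conditions the zero mode of $\psi$ remains an ordinary Berezin variable until the last integration, which is massive.)

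With $\uv=(1-f)D^{-1}$, whose kernel is integrable and rapidly decaying, put
\[
F_y=\tfrac12\big\langle\psi,\;y\bar h\s\,(1-\uv y\bar h\s)^{-1}\psi\big\rangle .
\]
For bounded $y$ we have $\|F_y\|\le C_L\rho$. We will show by induction that, up to factors independent of the external field,
\begin{equation}\label{rep}
\hat Z_\iota=\int\prod_{\text{shells}\,\ge j}\mathsf p_z(d\xi_\alpha)\;\E_{fD^{-1}}\exp\Big(e_j\!\int\bar h+\tfrac12\langle h,W_jh\rangle+U_j(\psi,S_jh)\Big).
\end{equation}
Here $h$ is the sum of the external field and the remaining shells, and
\begin{equation}\label{U}
U_j=F_{y_j}+\Omega_j+X_j,\qquad X_j=\nu_j\int\psi_1\psi_2+E_j .
\end{equation}
The potential $\Omega_j$ is of class $0$ and contains neither $\psi$ nor $z$, while $E_j$ is small. The multipliers $S_j,W_j$ are built from constant symmetric matrices $\chi_j$:
\begin{equation}\label{SW}
S_j=(1+\Delta_{j-1}\chi_{j-1})^{-1},\qquad W_j=\chi_{j-1}S_j+S_j^T(\chi_j-\chi_{j-1})S_j ,
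\end{equation}
with $S_0=1$ and $W_0=\chi_0$. Note that $S_j=1$ and $W_j=\chi_j$ for $|k|\le\frac12L^{-d}$. The omitted factors depend on $z$ only through the terms without legs. The potential $U_j$ does not depend on $N\ge j$.

\medskip
(1) \textit{Integration of fermions.} Suppose that $\int|G(k)|dk\le C$. The determinant bound of \cite{GK,Le}, see also \cite[App.~D]{GMR}, says that a truncated $\E_G$-expectation of monomials is at most
\[
C^{\#\text{fields}}\sum_{\text{trees}}\ \prod_{\text{lines }xy}|G(x-y)| ,
\]
where the lines join the monomials into a tree. Let $[G]$ be the sum over unit squares of $\sup|G(x)|(1+|x|)^2$.

\begin{lemma}\label{fermi}
For $\ff\ge C$, the map $\mathsf F_GU=\log\E_Ge^{U(\psi+\cdot)}$ is analytic on the ball $[G]\,\|U\|_{\ff,\bb}\le c$, and
\[
\|\E_GU\|_{\ff/4,\bb}\le\|U\|_{\ff,\bb},\qquad\|\mathsf F_GU-\E_GU\|_{\ff/4,\bb}\le C[G]\,\|U\|_{\ff,\bb}^2 .
\]
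Terms without $\psi$ pass through unchanged and need not be small. The same holds without the weights $(1+{\rm diam})^2$.
\end{lemma}

\pf Root each tree at a vertex of the highest class and integrate from the leaves. The mass of a kernel of class $l$, with a given leg in a given unit square, is at most $L^{2l}$ times its mass per unit area. So each line costs $[G]$. The weight $(1+{\rm diam})^2$ is submultiplicative along the tree. By Cayley's formula the sum over trees with $n'$ vertices, divided by $n'!$, costs $C^{n'}$ and a factor $e$ per leg. The latter is absorbed in the change of $\ff$.\qed

(2) \textit{Polymers.} Pave the plane by equal squares, called blocks. For a finite set $Y$ of blocks put $\omega(Y)=e^{3|Y|}(1+{\rm diam}\,Y)^2$, in block units.

\begin{lemma}\label{poly}
Let $\Phi_\alpha=1+\sum_Y\Phi_{\alpha,Y}$ be a block-periodic family of commuting kernels. Each $\alpha$ belongs to a block, $Y$ contains this block, and $\Phi_{\alpha,Y}$ has its legs in $Y$. Let $\E$ be a normalized linear functional which factorizes over products with disjoint unions of the sets $Y$. Suppose that for distinct indices $\alpha$
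\[
\Big\|\E\prod\Phi_{\alpha,Y_\alpha}\Big\|\le\prod\epsilon_{\alpha,Y_\alpha},\qquad\sum_{\alpha\in\text{\rm block}}\ \sum_Y\epsilon_{\alpha,Y}\,\omega(Y)\le\epsilon\le c ,
\]
where the norm is the total variation with the weights $\ff^p\bb^q\zz_j^r$. Then $\log\E\prod\Phi_\alpha$ has norm at most $C\epsilon$ per block, diameters being measured in block units. It is analytic in any parameter in which the $\Phi_{\alpha,Y}$ are analytic.
\end{lemma}

\pf Expand the product and group the overlapping sets $Y$. This gives a gas of non-overlapping polymers. One factor $e^{|Y|}$ in $\omega$ converts, by periodicity, the sum over roots into a sum over the sets containing a given block. A second pays for the sum over connected families. The third gives the Koteck\'y--Preiss condition \cite{KP}, that the norms of the activities of the polymers $Y\ni B$, weighted by $e^{|Y|}(1+{\rm diam}\,Y)^2$, have sum $O(\epsilon)$. The cluster expansion then converges absolutely with this weight.\qed

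(3) \textit{Integration of a phonon shell.} We drop the index $j$, and write $w\xi=\sum\xi_\alpha w_\alpha$ for the field of the shell $j$, so that $ww^T=\Delta$.

\begin{lemma}\label{bose}
Suppose that $\chi_j$ and $\chi_{j-1}$ lie between $-g^{-1/2}$ and $M/g$, that $|\chi_j-\chi_{j-1}|\le g^{-1/2}$, and that $\|U\|\le C_*$. Let $h=iw\xi+h'$, where $h'$ has momenta $|k|\le L^{-d-1}$. Put $S'=(1+\Delta\chi)^{-1}$. Then
\[
\int\prod\mathsf p_z(d\xi_\alpha)\,e^{\frac12\langle h,Wh\rangle+U(\psi,Sh)}={\rm const}\cdot e^{\frac12\langle h',\chi S'h'\rangle+(U+U^\sharp)(\psi,S'h')},
\]
where $U^\sharp$ is of class $d$ and
\[
\|U^\sharp-\mathcal BU\|'\le g^{7/5},\qquad\mathcal BU=-\tfrac12{\rm Tr}\,\tilde\Delta\,\partial_h^2U-\tfrac12\langle\partial_hU,\tilde\Delta\,\partial_hU\rangle .
\]
The symbol $\tilde\Delta$ is smooth and supported in $\frac12L^{-d-1}\le|k|\le L^{-d}$, and $|\tilde\Delta(k)|\le Cg$. In particular $\|U^\sharp\|'\le C_*g$.
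\end{lemma}

\pf \textit{Completing the square.} By (\ref{SW}) we have $-Cg^{-1/2}\le W\le C/g$ and $|S|\le C$. So $\Gamma=(1+w^TWw)^{-1}$, a convolution on the lattice of the shell, satisfies $c\le\Gamma\le\frac32$. Put
\[
\tilde h=S'h',\qquad m=iw^T\chi\tilde h,\qquad\tilde w=iSw,\qquad\tilde\Delta=Sw\Gamma w^TS^T .
\]
On the momenta of $h'$ we have $S=1$ and $W=\chi$. Therefore
\[
-\tfrac12|\xi|^2+\tfrac12\langle h,Wh\rangle=\tfrac12\langle h',\chi S'h'\rangle-\tfrac12\langle\xi-m,\Gamma^{-1}(\xi-m)\rangle,\quad Sh=\tilde h+\tilde w(\xi-m).
\]
The symbols of $g^{-1/2}w$, $g^{-1/2}\tilde w$ and $\Gamma^{-1}$ obey the bounds of (a) with constants $C$, and they vary only on $O(\log L)$ dyadic annuli. So their kernels have $L^1$ norms at most $C\log L$, in the units of the shell. Give $\tilde h$ the weight $\rho L^{-1/4}$, and put $\epsilon_L=CL^{-1/8}\log^2L$. By the definition of $A$,
\begin{equation}\label{drift}
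\big(1+\|\Gamma^{-1}\|_{\ell^1}\big)\|m_\alpha\|\le\epsilon_LA,\qquad A\sup_x\sum_\alpha|\tilde w_\alpha(x)|\le\epsilon_L\rho .
\end{equation}
The same bounds show that the actual values of the remaining fields lie in the domain of convergence of all our series.

\textit{Centering.} Let $0\le\phi\le1$ be smooth, equal to $1$ on $[-A/2,A/2]$ and to $0$ outside $[-A,A]$, with $|\phi'|\le3/A$. Deform each contour by $\xi_\alpha=\zeta_\alpha+m_\alpha\phi(\zeta_\alpha)$, with $\zeta_\alpha\in[-A,A]$. To include the atoms of $\mathsf p_z$, \textit{mark} each $\alpha$ independently with probability $e^{-A^2/8}$. For a marked $\alpha$ we put $\xi_\alpha=0$ and write $z=\frac z2\int_{-1}^1d\zeta_\alpha$. Call $\alpha$ \textit{bad} if it is marked or if $|\zeta_\alpha|>A/2$.

In all cases $\xi_\alpha-m_\alpha=\zeta_\alpha+m'_\alpha$, where $m'_\alpha=0$ unless $\alpha$ is bad, and $\|m'_\alpha\|\le\|m_\alpha\|+1$. Apart from a constant, each $\alpha$ carries a weight $\pi_\alpha$. For an unmarked $\alpha$ it is the Jacobian $1+m_\alpha\phi'(\zeta_\alpha)$, and for a marked one it is a bounded multiple of $ze^{A^2/8}$. We put $\pi_\alpha=m'_\alpha=0$ outside the range of $\zeta_\alpha$. Thus $\|\pi_\alpha\|\le2$, and $\pi_\alpha=1$ unless $\alpha$ is bad.

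\textit{Finite range.} Let $R$ be the power of $2$ nearest to $g_0^{-1/200}$, and take blocks of side $RL^d$. Truncate the kernel of $\Gamma^{1/2}$ at distance $RL^d$, and let $\Gamma_R$ be the square of the result. Since the symbol is smooth, the weighted $\ell^1$ norm of $\Gamma^{-1}-\Gamma_R^{-1}$ is at most $g^{10}$. Let $\zeta$ be Gaussian with covariance $\Gamma_R$. Each $\zeta_\alpha$ is a function of independent variables situated in nine adjacent blocks. Let $\bar\zeta_\alpha$ be the point of $[-A,A]$ nearest to $\zeta_\alpha$. Then $e^{U^\sharp}$ is a constant times
\[
\E\prod\pi_\alpha\;\exp(u^{(1)}+u^{(2)}+u^{(3)}).
\]
Here $u^{(1)}$ is the part of $U(\tilde h+\tilde w\bar\zeta)-U(\tilde h)$ which is linear in $\bar\zeta$, $u^{(2)}$ is the rest of this difference, and
\begin{align*}
u^{(3)}={}&U(\tilde h+\tilde w(\bar\zeta+m'))-U(\tilde h+\tilde w\bar\zeta)\\
&-\langle m',\Gamma^{-1}(\bar\zeta+\tfrac12m')\rangle-\tfrac12\langle\bar\zeta,(\Gamma^{-1}-\Gamma_R^{-1})\bar\zeta\rangle .
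\end{align*}

\textit{Expansion.} Expand these sums into monomials, and attach each monomial to one of its indices $\alpha$. We choose an index carrying $m'$ if there is one. Otherwise we choose, among the first two indices, the one with the larger $|\bar\zeta_\alpha|$. Let $Y$ consist of the blocks which contain the legs of the monomial, or independent variables on which it depends. The factor $\omega(Y)$ costs a constant per leg, since the blocks are much larger than the ranges of $\tilde w$ and $\Gamma^{-1}$. For $L$ large this constant is absorbed by $\epsilon_L$ and by the passage from $\|\cdot\|$ to $\|\cdot\|'$. Bounding all the variables other than those at $\alpha$ by (\ref{drift}), we find that $\sum_Y\omega(Y)\|u^{(i)}_{\alpha,Y}\|'$ is at most
\[
C_*\sqrt g\,|\zeta_\alpha|,\qquad C_*g\,\zeta_\alpha^2,\qquad g^8+10^{-2}A^2\,\mathbf 1_{\alpha\text{ bad}}
\]
for $i=1,2,3$ respectively. Introduce two complex parameters and put
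\[
\Phi_\alpha=\exp\big(su^{(1)}_\alpha+s^2u^{(2)}_\alpha\big)\Big[1+s'\big(\pi_\alpha e^{u^{(3)}_\alpha}-1\big)\Big].
\]
Expanding the exponentials writes $\Phi_\alpha$ as $1+\sum_Y\Phi_{\alpha,Y}$, with majorants depending only on $\zeta_\alpha$ and on the mark of $\alpha$.

Since $c\le\Gamma_R\le2$, the joint density of any $n'$ of the $\zeta_\alpha$ is at most $C^{n'}$ times the density of independent centered Gaussians of variance $2$. For the latter, an index is bad with probability at most $2e^{-A^2/16}$. A block contains $2R^2$ indices. So Lemma \ref{poly} applies, with $\epsilon\le C_*/R$, whenever $|s|\le g^{-1/2}R^{-3}$ and $|s'|\le g^{-5}$.

By Cauchy's estimate, the logarithm at $s=s'=1$ differs from its second order Taylor polynomial in $s$ at $s'=0$ by $O(g^{3/2}R^9)$ per block. The return to our norm costs a factor $C_*R^2$. The Taylor polynomial is $\E u^{(2)}+\frac12\E(u^{(1)})^2$. The covariance of $\bar\zeta$ is $\Gamma+O(g^5)$, and the terms of degree three or more in $\bar\zeta$ have expectation $O(C_*g^{3/2})$. So this polynomial equals $\mathcal BU+O(C_*g^{3/2})$, and the total error is less than $g^{7/5}$.

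Finally, the integral we started from is invariant under $L^d\Z^2$ and under the lattice symmetries. It is also real, by $\xi\mapsto-\xi$. We average the kernels of $U^\sharp$ accordingly.\qed

(4) \textit{Rescaling.} Suppose that $\psi$ is restricted to $|k|\le1/L$ and $h$ to $|k|\le L^{-d-1}$. Let $\mathsf R$ denote the passage to the units of step $j+1$. It lowers each class $l\ge1$ by one.

Consider the terms of class $0$ which contain no $z$ and have $p/2+q\le2$. Their kernels have period $1$ and act on fields of small momenta, so they may be replaced by their averages over all translations. Expand the fields around the first leg, to first order if $(p,q)=(2,0)$ and to order zero otherwise. The local term with $p=4$ vanishes, because $\psi$ has two components. By the rotation and reflection symmetries the others form, after rescaling, a \textit{local part}
\begin{equation}\label{loc}
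\hat\nu\int\psi_1\psi_2+\frac\kappa2\langle\psi,D\psi\rangle+\hat y\int\bar h\,\psi_1\psi_2+\hat e\int\bar h+\frac12\langle h,\hat\chi h\rangle .
\end{equation}
Its coefficients are real, and $e_\pm$ are eigenvectors of $\hat\chi$. Let $\mathsf R'U$ be $\mathsf RU$ with the local part removed.

\begin{lemma}\label{resc}
$\|\mathsf R'U\|_{8L^{1/4},\,\rho}\le CL^{-1/4}\,\|U\|_{L^{1/8}/4,\;\rho L^{-1/4}}$.
\end{lemma}

\pf Between these two norms, rescaling multiplies a term by at most $32^pL^{2-\frac34(p/2+q)}$. This is $O(L^{-1/4})$ if $p/2+q\ge3$. Terms of class $l\ge1$, and terms containing $z$, gain a further $L^{-3}$ from their weights.

It remains to consider the Taylor remainders; for $(p,q)=(0,1)$ there is none. A derivative of a field is a convolution with a kernel of range $L$ and norm $C/L$. So the part of a remainder with diameter at most $L$ gains $L^{-2}$ if $(p,q)=(2,0)$, and $L^{-1}$ otherwise. The part with larger diameter gains $L^{-2}$ directly from the weight $(1+{\rm diam})^2$.\qed

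(5) \textit{The first step.} Put $\nu_0=4\ell_0(K-K_c)$.

\begin{lemma}\label{first}
If $|\nu_0|\le\nu^*$, then (\ref{rep}) and (\ref{U}) hold for $j=0$ with $y_0=4$,
\[
\|E_0\|\le C_L\rho\nu^*,\qquad\|\Omega_0\|+|\chi_0|\le C_* ,
\]
and $\Omega_0$ has no local part.
\end{lemma}

\pf We work in lattice units, but measure diameters in units $\ell_0$. The short-range interaction is a constant times $\prod(1+c_{bb'}\varepsilon_b\varepsilon_{b'})$, with rapidly decaying $c_{bb'}=O(C_*g)$. In the Grassmann integral a product of distinct $\varepsilon_b$ is represented by the product of the $1-2t_b\Theta_b$. By Lemma \ref{poly}, applied to this substitution, the interaction becomes a potential of norm at most $C_*g$.

Near $k=0$, eliminate the two massive components of $\theta$ by a Schur complement. The critical covariance becomes a smooth symbol plus $\Pi(k)(D+D_1)^{-1}\Pi(-k)^T$. Here $\Pi$ and $D_1=O(|k|^2)$ are analytic, and $\Pi(0)$ is the map (\ref{null}). Hence $\theta=\theta^0+\Pi\psi$, where $\psi$ has covariance $f(D+fD_1)^{-1}$ with $f=f(\ell_0k)$. The covariance $G^0$ of $\theta^0$ has a smooth symbol, and a dyadic decomposition gives
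\[
G^0(x)=\ell_0^{-1}\Pi(0)\uv(x/\ell_0)\Pi(0)^T+O\big((1+|x|)^{-2}(1+|x|/\ell_0)^{-10}\big),
\]
the first term being omitted at $x=0$. We move $D_1$ from the covariance to $E_0$, at the cost $C_L/\ell_0$.

Write $\sum(t_b-t_c)\Theta_b=\frac12\langle\theta,\mathcal V\theta\rangle$. Its norm is $O(\rho/\ell_0)$, while $[G^0]\le C\ell_0$. So Lemma \ref{fermi} allows us to integrate $\theta^0$. The terms without $\psi$ give $e_0$, $\chi_0$ and $\Omega_0$. By (\ref{gauss}) the others are, up to $C_*g$,
\[
\tfrac12\langle\Pi\psi,\mathcal V(1-G^0\mathcal V)^{-1}\Pi\psi\rangle .
\]
In this geometric series linearize $\mathcal V$, replace $G^0$ by its main term and $\Pi$ by $\Pi(0)$, and replace sums by integrals. The gradient of $G^0$ has $\ell^1$ norm $O(\log\ell_0)$, and the fields vary on the scale $\ell_0$. So each replacement costs a relative error $O(\ell_0^{-1}\log\ell_0)$ per vertex. What remains is $F_4$ evaluated at $h+\nu_0/4$, which equals $F_4+\nu_0\int\psi_1\psi_2+O(C_L\rho\nu^*)$. We finish by taking $\ell_0$ large and then $g_0$ small.\qed

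\section{Choice of the parameters and proof of Proposition \ref{heat}}

Put $\bar\chi_j=2e_+\cdot\chi_je_+$, so that $\langle h,\chi_jh\rangle=\bar\chi_j\int t^2$ when $h_1=h_2=t$. We perform step $j$ as long as
\begin{equation}\label{go}
|\nu_j|\le\nu^*,\qquad\bar\chi_j\le M/g .
\end{equation}
We assume inductively the hypotheses of Lemma \ref{bose} and the bounds
\begin{equation}\label{ind}
y_-\le y_j\le y_+,\qquad\|E_j\|\le C_L\rho\nu^*,\qquad\|\Omega_j\|\le\|\Omega_0\|+2 .
\end{equation}
The constants $y_\pm>0$ are specified below and depend only on $V$ and $M$. We take $\nu^*$ so small that $\|X_j\|\le\rho$.

\medskip
(1) \textit{One step.} Integrate the shell $j$ by Lemma \ref{bose}. Then integrate the fermions with covariance $G=(f(k)-f(Lk))D^{-1}$, for which $[G]\le C_L$. By Lemma \ref{fermi} the result is
\begin{equation}\label{lin}
\mathsf F_GF_y+\Omega+\mathsf T(X+U^\sharp)+O(C_L\|X\|^2+C_*g^2).
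\end{equation}
Here $\mathsf T$ is the derivative of $\mathsf F_G$ at $F_y$, and $\mathsf T=\E_G+O(C_L\rho)$.

By (\ref{gauss}), $\mathsf F_GF_y$ is the sum of a term which rescales exactly to $F_y$ and of a term $\Omega^y$ without $\psi$. We put $\Omega_{j+1}=\mathsf R'(\Omega_j+\Omega^y)$, which preserves the last bound in (\ref{ind}). For $h_1=h_2=t$, the term of order $t^2$ in $\Omega^y$ is, per unit area,
\[
\frac{y^2t^2}2\int\frac{(1-f(Lk))^2-(1-f(k))^2}{|k|^2}\,\frac{dk}{(2\pi)^2}=\frac{y^2t^2}2\cdot\frac{\log L}{2\pi}.
\]
We add the local part of $\Omega^y$ to $e_j$ and $\chi_j$.

Now rescale the remaining terms of (\ref{lin}), and let (\ref{loc}) be their local part. We add $\hat e$ to $e_j$ and $\hat\chi$ to $\chi_j$. Since the potential is a function of $S'h'$, this reproduces (\ref{SW}). We absorb $\hat y$ by replacing $F_y$ with $F_{y+\hat y}$. Finally we absorb $\kappa$ in the covariance, as in \cite{BG}. The covariance becomes
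\[
fD^{-1}(1-\kappa f)^{-1}=(1-\kappa)^{-1}fD^{-1}+G_\kappa ,
\]
where $G_\kappa$ is smooth and $[G_\kappa]\le C|\kappa|$. We integrate $G_\kappa$ by Lemma \ref{fermi} and rescale $\psi$ by $(1-\kappa)^{-1/2}$. Thus
\[
y_{j+1}=(y_j+\hat y)/(1-\kappa),\qquad\nu_{j+1}=\hat\nu ,
\]
and all the other terms form $E_{j+1}$.

The two absorptions produce corrections of two kinds. The first are terms with $q\ge2$ or with $p=0$, of norm at most $C_L\rho\|X+U^\sharp\|'$. The second are of second order in $X+U^\sharp$. So Lemma \ref{resc} gives, for $L$ large and then $\rho$ small,
\begin{align}
\|E_{j+1}\|&\le\tfrac12\|E_j\|+C_L\rho|\nu_j|+C_*g,\label{fE}\\
|\nu_{j+1}-L\nu_j|&\le C_L(\|E_j\|+\rho|\nu_j|)+C_*g,\label{fnu}\\
\chi_{j+1}-\chi_j&=\frac{y_j^2\log L}{4\pi}\,e_+e_+^T+O(C_\rho\|X_j\|+C_*g).\label{fchi}
\end{align}
The first inequality preserves the bound on $E_j$ in (\ref{ind}). The second gives
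\begin{equation}\label{cone}
|\nu_{j+1}-L\nu_j|\le\nu^* .
\end{equation}
Take the $\ell^p$ norms of (\ref{fE}) and (\ref{fnu}) over the steps performed, and use $|\nu_{j+1}|\le(L+1)\nu^*$. This yields
\begin{equation}\label{sum}
\sum_{i\le j}\|X_i\|^p\le C_L(\nu^*)^p+C_*g^p(j+1),\qquad p=1,2 .
\end{equation}

(2) \textit{The drift of $y$.} The obvious bound on $y_{j+1}-y_j$ contains a constant which depends on $d$. This is not enough, because $d$ has to be chosen in terms of the number of steps. We therefore correct $\log y$ by a linear functional of $X$.

Set $z=0$ and $h_1=h_2=t$, and write $F_y=\frac12\langle\psi,\Sigma_t\psi\rangle$. Average a potential $X$ over translations and convolve it with the Gaussian of covariance
\[
\tilde G_t=(1-G^{\rm ir}\Sigma_t)^{-1}G^{\rm ir},\qquad G^{\rm ir}=fD^{-1}.
\]
Let $\frac12\langle\psi,\Xi\psi\rangle$ be the quadratic part of the result. By symmetry, to first order in $k$ and $t$,
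\[
\Xi=\Xi_0\s+\Xi_1D(k)+\Xi_2t\,\s .
\]
We define $\mathcal J_y(X)=\Xi_1+\Xi_2/y$. More precisely, we first multiply $G^{\rm ir}$ by $1-f(k/k_0)$, and let $k_0\to0$ after differentiating.

This limit exists, and
\begin{equation}\label{J}
|\mathcal J_y(X)|\le C_\rho\|X\|',\qquad|\partial_y\mathcal J_y(X)|\le C_\rho\|X\|' .
\end{equation}
Indeed, the convolution at $t=0$ is controlled by the determinant bound. The only singular term comes from $\partial_t\tilde G_t=yf^2|k|^{-2}\s$. The kernel of this symbol is a divergent constant times $\s$, plus a convergent function bounded by $C\log(2+|x|)$. The constant is contracted with the quartic kernel at zero momenta, which vanishes because $\psi$ has two components. The logarithm is controlled by the weight $(1+{\rm diam})^2$.

\begin{lemma}\label{drifty}
The quantity $\mathcal I_j=\log y_j+\mathcal J_{y_j}(X_j)$ satisfies
\[
|\mathcal I_{j+1}-\mathcal I_j|\le C_0\,g\,y_j^2\log L+C_\rho\|X_j\|^2+C_*g^{7/5},
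\]
where $C_0$ depends only on $V$ and $M$, and not on $y_\pm$.
\end{lemma}

\pf We first show that $\mathcal J_y(\mathsf{RT}X)=\mathcal J_y(X)$. For constant $h$, completing the square shows that $\mathsf TX$ is the convolution of $X$ with the Gaussian $(1-G\Sigma_t)^{-1}G$, evaluated at $(1-G\Sigma_t)^{-1}\psi$. A subsequent convolution with the $\tilde G_t$ of the next scale gives the total covariance $\tilde G_t$. The external legs are unchanged, since $G$ vanishes near $k=0$. The coefficients $\Xi_1,\Xi_2$ are invariant under rescaling.

Next, the value of $\mathcal J_y$ on (\ref{loc}) is $\kappa+\hat y/y$. To first order this is the change of $\log y$ caused by the two absorptions. Their corrections with $q\ge2$ or $p=0$ are annihilated by $\mathcal J_y$. Hence, by (\ref{lin}), (\ref{J}) and Lemma \ref{bose},
\[
\mathcal I_{j+1}-\mathcal I_j=\mathcal J_y\big(\mathcal B(F_y+\Omega)\big)+O(C_\rho\|X\|^2+C_*g^{7/5}).
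\]

The first term can be computed. The potential $\Omega$ does not contribute, since after the averaging $\partial_h\Omega$ is constant and $\tilde\Delta(0)=0$. For the same reason, the contraction of the two fermions within one factor $\partial_hF_y$ gives zero. In all the other terms the momenta are $k$ and $k+k'$, where $k$ is small and $k'$ is in the support of $\tilde\Delta$. At these momenta $\uv=0$ and $f=1$. Only the exchange graph is left:
\[
\Xi=\pm\frac{y^2}2\int\big(e_+\cdot\tilde\Delta(k')e_+\big)\;\s\,\big(D(k+k')-yt\s\big)^{-1}\s\;\frac{dk'}{(2\pi)^2}.
\]
Differentiating in $k$ and $t$, we get $|\mathcal J_y|\le Cy^2\int|\tilde\Delta(k')||k'|^{-2}dk'\le C_0gy^2\log L$.\qed

(3) \textit{The parameters.} We put $y_\pm=4\exp(\pm(8\pi MC_0+1))$, and fix $L$ and $\rho$ as required above. For $\nu^*$ small, (\ref{fchi}) gives
\[
\bar\chi_{j+1}-\bar\chi_j\ge\frac{y_j^2\log L}{4\pi}.
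\]
Together with (\ref{go}), this implies
\begin{equation}\label{clock}
\sum_{i\le j}y_i^2\log L\le8\pi M/g,\qquad\text{hence}\qquad L^{j+1}\le e^{C/g}.
\end{equation}
We sum the bound of Lemma \ref{drifty}, using (\ref{sum}), (\ref{J}) and (\ref{clock}), and find
\[
|\log(y_{j+1}/4)|\le8\pi MC_0+C_\rho\nu^*+C_*g^{2/5}.
\]
This preserves the first bound in (\ref{ind}). By (\ref{fchi}) and (\ref{sum}), the eigenvalue of $\chi_j$ along $e_-$ stays bounded by $C_*$. So the hypotheses of Lemma \ref{bose} are preserved too, and the induction is closed.

The constant $C$ in (\ref{clock}) does not depend on $d$. We can therefore choose $d$ so large that, for every possible number $N$ of steps,
\begin{equation}\label{d}
e^{-A^2/4}=\exp\big(-\rho^2L^{2d-1/4}/(4g_0)\big)\le L^{-7N}e^{-1/g}.
\end{equation}
Then we fix $\nu^*$, and $\ell_0$ with $4\ell_0\epsilon>\nu^*$. Last of all we take $g_0$ small.

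\medskip
(4) \textit{The choice of the point.} The numbers $A$, $R$, $\zz_j$ depend on $g_0$ only, and our expansions converge uniformly. So $\nu_j$ and $\chi_j$ are continuous in $(K,g)$ where they are defined. Let $\mathcal C_\pm\subset\mathcal C$ be the set where either $\pm\nu_0>\nu^*$, or the flow stops at a step $j$ with $\pm\nu_j>\nu^*$ and $\bar\chi_j<M/g$. These two sets are disjoint and non-empty. They are open in $\mathcal C$, since $\bar\chi_j$ increases and since, by (\ref{cone}), $\nu_j=\pm\nu^*$ forces $\pm\nu_{j+1}>\nu^*$.

As $\mathcal C$ is connected, it contains a boundary point $(K,g)$ of $\mathcal C_+$. This point is a limit of points of $\mathcal C_+$ with a common stopping time $j$. So its own flow reaches the step $j$, with $\nu_j\ge\nu^*$ and $\bar\chi_j\le M/g$. The flow stops at $N\in\{j,j+1\}$. Since the point is not in $\mathcal C_+$, we have
\[
\nu^*<\nu_N\le(L+1)\nu^*,\qquad\bar\chi_N\ge M/g,\qquad|K-K_c|\le\epsilon .
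\]
We use this $N$ in the definition of $\hat Z$, and put $\ell=\ell_N\le e^{C/g}$.

\medskip
(5) \textit{The last integration.} Now no shells are left, and $h$ is the external field. Put $\tau=\rho\nu^*$, give $h$ the weight $2\tau$, and drop the weights $(1+{\rm diam})^2$. Absorb the mass in the covariance, which becomes $G=f(D-\nu_Nf\s)^{-1}$. Then $\int|G(k)|dk\le C$ and $[G]\le C/\nu^*$, while $F_{y_N}+E_N$ has norm at most $C_L\rho\nu^*$. So Lemma \ref{fermi} applies once more. For $|z|\le\zz_N$ we obtain
\begin{equation}\label{fin}
\hat Z_\iota(h,z)=c_{\iota,n}\exp\Big(|\Lambda|\mathcal E(z)+e_N\!\int\bar h+\tfrac12\langle h,W_Nh\rangle+U^{\rm fin}(S_Nh)+o(|\Lambda|)\Big).
\end{equation}
Here $c_{\iota,n}\ne0$ does not depend on $h$ or $z$. The function $\mathcal E$ collects the terms without legs. Both $\mathcal E$ and the norm of $U^{\rm fin}$ are bounded by $C_*$, and both $\mathcal E$ and $U^{\rm fin}$ are analytic in $z$.

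Take $h_1=h_2=t$ with $|t|\le\tau$; in lattice units this is $t/\ell$. By (\ref{four}), $\log\hat Z=\max_\iota\log|\hat Z_\iota|+O(1)$. Hence, for large $n$,
\begin{equation}\label{quad}
\frac{\ell^2}{|\Lambda|}\log\hat Z(h,z_0)=c_0(n)+c_1t+\tfrac12\bar\chi_Nt^2+O(C_*).
\end{equation}
It remains to show that the two error terms in Lemma \ref{comp} are at most $C_*|\Lambda|/\ell^2$.

By Cauchy's estimate in $z$, the second term is at most $C_*\ell^2|\Lambda|z_0/\zz_N$. This is small enough by (\ref{d}).

By (\ref{four}), the first term is bounded by $\sum_\iota|\frac g2\,{\rm Tr}(Qf_N^2\,\partial_h^2\hat Z_\iota)/\hat Z_\iota|$. We differentiate (\ref{fin}), in which the error $o(|\Lambda|)$ is a potential of norm $o(1)$. There are three contributions, which we count per unit area at scale $\ell$.
\begin{itemize}
\item The form $W_N$ contributes at most $C$, since $g|W_N|\le C$.
\item The second derivative of $U^{\rm fin}$ contributes at most $C_*g$, since the kernel of $S_NQf_N^2S_N^T$ is bounded.
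\item The square of the first derivative of the exponent contributes $o(1)$. Indeed, this derivative has period $L^d$, so its only Fourier component in the support of $f_N$ is the constant one. By symmetry, up to $o(1)$, the constant is parallel to $e_+$, and $Q(0)e_+=0$.
\end{itemize}
Thus (\ref{quad}) holds with $Z(K+t/\ell,g)$ in place of $\hat Z$. Letting $n\to\infty$ we obtain Proposition \ref{heat}, and with it Theorem \ref{main}.\qed

\end{document}
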